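\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Singularity of random band matrices]{The sharp singularity exponent for random band matrices of arbitrary bandwidth}
\author{Claude}
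\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Tikhomirov, an $n\times n$ matrix of independent uniform signs is singular with probability $(1/2+o(1))^n$. We determine the corresponding exponent for band matrices. Let $A$ have independent complex entries, and suppose that the entries with $|i-j|\le d$ have no atom larger than $\beta<1$. The other entries are arbitrary. We prove that, uniformly in $n\ge d$,
\[
\PP(A\text{ is singular})\le e^{o(d)}\big(\beta^{d}+n\beta^{2d}\big),
\]
and that the term $\beta^d$ can be dropped when the band is periodic. Both bounds are optimal up to the factor $e^{o(d)}$, and they place the threshold for invertibility at $d=\frac12\log_{1/\beta}n$. The previous bound for this model, due to Han, was $\exp(-\Omega(n^{\alpha/2}))$, for integer entries and $d\ge n^\alpha$ with $\alpha>2/3$.

The case $d=n$ gives the sharp bound $(\beta+o(1))^n$ for dense matrices with arbitrary independent entries. We also record a bound for symmetric band matrices that is exponentially small in the bandwidth.
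\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the probability that a random band matrix is singular. We first recall what is known for dense matrices. Let $P_n$ be the probability that an $n\times n$ matrix of independent uniform signs is singular. Koml\'os \cite{Komlos} showed that $P_n\to0$, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} showed that the decay is exponential. The base was lowered by Tao and Vu \cite{TV} and by Bourgain, Vu and Wood \cite{BVW}, until Tikhomirov \cite{Tik} proved $P_n=(1/2+o(1))^n$. Jain, Sah and Sawhney \cite{JSS} treated every fixed finitely supported real law, and Hu, Song and Wu \cite{HSW} have recently obtained $P_n=(2+o(1))n^22^{-n}$.

These sharp results concern identically distributed entries, and their proofs approximate kernel vectors in the Euclidean norm. Less is known if one assumes only that the entries are independent with atoms at most $\beta$, a class that contains every deterministic shift of a sign matrix. The bound $(\sqrt\beta+o(1))^n$ is proved in \cite{BVW} when all entries take values in a common set of bounded size. For general real entries, an exponential bound $e^{-c_\beta n}$ follows from the work of Hunter, Kwan and Sauermann \cite{HKS} and of Polavarapu \cite{Pol}.

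For band matrices with discrete entries, invertibility has mostly been studied as a step towards the circular law. Jain, Jana, Luh and O'Rourke \cite{JJLO} treated block band matrices. Han \cite{HanOpt} recently proved the circular law for that model, and invertibility with probability $1-o(1)$, for bandwidth $d\gg\log n$. Scalar bands of polynomial width are considered in \cite{HanCirc}.

The work closest to ours is Han's paper \cite{Han}. There the entries with $|i-j|\le d$ are uniform signs plus integer shifts, and the other entries are arbitrary independent integers. For $n^\alpha\le d\le n^{1-c}$ with $\alpha>2/3$, \cite[Theorem 1.1]{Han} bounds the singularity probability by $\exp(-\Omega(n^{\alpha/2}))$. It is conjectured in \cite[Remark 1.7]{Han} that a bound of exponential type holds for $\alpha>1/2$, or even for $\alpha>0$, and that the exponent can be raised to $n^\alpha$ in some range. The sharp heuristic, described in \cite[Remark 1.4]{Han}, is that singularity should have the same exponential order as the simplest degeneracies of the rows.

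We prove these conjectures and find the optimal exponent for every bandwidth, with no assumption of integrality or of moments. A \emph{pattern} on $[n]=\{1,\dots,n\}$ is a reflexive and symmetric relation $\sim$. Given $\beta\in(0,1)$, we say that $A=(a_{ij})_{i,j\in[n]}$ is \emph{$\beta$-random on the pattern} if its entries are independent complex random variables and
\[
\sup_{x\in\CC}\PP(a_{ij}=x)\le\beta\qquad\text{whenever }i\sim j.
\]
The laws of the other entries are unrestricted. We consider three patterns.
\begin{itemize}
\item The \emph{band}: $1\le d\le n$, and $i\sim j$ if $|i-j|\le d$.
\item The \emph{periodic band}: $2d+1\le n$, and $i\sim j$ if $\min(|i-j|,n-|i-j|)\le d$.
\item The \emph{block band}: $[n]$ is divided into $n/d\ge3$ consecutive blocks of length $d$, and $i\sim j$ if the blocks of $i$ and $j$ are equal or cyclically adjacent.
\end{itemize}

\begin{theorem}\label{thm:main}
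For every $\beta\in(0,1)$ and $\eps>0$ there is $C=C(\beta,\eps)$ with the following property. If $A$ is $\beta$-random on one of these patterns, then
\[
\PP(A\text{ is singular})\le Ce^{\eps d}\cdot
\begin{cases}
\beta^d+n\beta^{2d}&\text{for the band},\\
n\beta^{2d}&\text{for the periodic band},\\
n\beta^{3d}&\text{for the block band}.
\end{cases}
\]
\end{theorem}

The matrices of \cite[Theorem 1.1]{Han} are $\frac12$-random on the band. They are therefore singular with probability at most $(1/2+o(1))^d$ as soon as $d\ge\log_2n$. The following examples show that no exponent in Theorem \ref{thm:main} can be improved.

\begin{example}[Zero rows]\label{ex:zero}
For a pattern, write
\begin{equation}\label{eq:Z}
N(i)=\{j:j\sim i\},\qquad Z=\sum_{i=1}^n\beta^{|N(i)|}.
\end{equation}
Let $A$ be $\beta$-random, with each entry on the pattern equal to $0$ with probability exactly $\beta$, and with all other entries zero. Then some row vanishes with probability at least $1-e^{-Z}\ge\frac12\min(1,Z)$. For the three patterns we have, respectively,
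\[
Z\ge\tfrac\beta2(\beta^d+n\beta^{2d}),\qquad Z=n\beta^{2d+1},\qquad Z=n\beta^{3d}.
\]
For $\beta=1/2$ one can take entries uniform on $\{0,2\}$, which are allowed in \cite{Han}.

In particular, fix $\eta>0$. If $d\ge(\frac12+\eta)\log_{1/\beta}n$, then every $\beta$-random band matrix is invertible with probability $1-o(1)$. If $d\le(\frac12-\eta)\log_{1/\beta}n$, then the band matrix above is singular with probability $1-o(1)$.
\end{example}

\begin{example}[Block band matrices of signs]
Put independent uniform signs on the block band and zeros elsewhere, with $d\ge2$. There are at least $n/3$ disjoint pairs of rows with both rows in the same block. Each pair coincides with probability $2^{-3d}$, independently of the others. So the singularity probability is $e^{o(d)}\min(1,n2^{-3d})$, and this model has a sharp invertibility threshold at $d=\frac13\log_2n$.
\end{example}

Along the way we prove the following result for dense matrices. To our knowledge it is new even for $k=1$ and a sign matrix with an arbitrary deterministic shift.

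\begin{theorem}\label{thm:dense}
Fix $\beta\in(0,1)$, $\eps>0$ and an integer $k\ge1$. Let $n$ be sufficiently large in terms of these parameters. If $A$ is an $n\times n$ matrix with independent complex entries, none of which has an atom larger than $\beta$, then
\[
\PP(\corank A\ge k)\le(e^\eps\beta)^{kn}.
\]
\end{theorem}

For i.i.d.\ signs this is due to Tikhomirov \cite{Tik} when $k=1$. For i.i.d.\ Bernoulli entries and fixed $k$ it is due to Jain, Sah and Sawhney \cite{JSSrank}. Our proof uses neither result.

\begin{remark}
Gaussian elimination along the diagonal (Lemma \ref{lem:schur}), combined with the dense bound of \cite{Pol}, already gives $O(ne^{-c_\beta d})$ for real entries. The substance of Theorem \ref{thm:main} is the value of the exponent. Elimination alone cannot reach it, even with Theorem \ref{thm:dense} as input: a full diagonal block of the band has at most $d+1$ rows, whereas a typical row has $2d+1$ random entries.
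\end{remark}

\begin{remark}
We do not determine the subexponential factor in Theorem \ref{thm:main}, and we do not estimate the least singular value. The theorem is optimal for the class of $\beta$-random matrices, but a particular member of the class may be singular less often. For instance, we claim no matching lower bound for a scalar band of unshifted signs.
\end{remark}

The proof in \cite{Han} counts kernel vectors over a finite field, one interval of length about $d$ at a time. We stay over $\CC$ and use two different ideas.

The first is an inverse Littlewood--Offord theorem in the form of a covering statement, Theorem \ref{thm:cover}. Give a subspace of codimension $c$ in $\CC^m$ the size $q^{-c}$, as if $\CC$ had $q$ elements. We show that the vectors with concentration probability at least $1/q$ have a fractional cover by subspaces of superexponentially small total size. This plays the role of the inversion of randomness in \cite{Tik}. It involves only exact linear relations, so shifts and large entries do not affect it.

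The second idea is localization. Given a kernel vector, we move to a row at which its concentration probability is nearly a local maximum. We then use only the $O(d)$ rows around that one. The rest of the matrix enters only through the corank of a principal submatrix, so losses do not accumulate along the band.

\subsection{Symmetric band matrices}

For dense symmetric sign matrices, Campos, Jenssen, Michelen and Sahasrabudhe \cite{CJMS} proved an exponential bound, and the sharp rate is the subject of the preprint \cite{OAI}. Liang, Yu and Yu \cite{LYY} extended the exponential bound to arbitrary real entries with bounded atoms. For symmetric periodic bands, \cite[Theorem 1.8]{Han} gives $\exp(-\Omega(n^{\alpha/2}))$ when $d\ge n^\alpha$ and $\alpha>2/3$. Elimination and the main theorem of the preprint \cite{LYY} improve this as follows.

\begin{theorem}\label{thm:sym}
For every $\beta\in(0,1)$ there is $c>0$ with the following property. Let $1\le d\le n$, and let $S=(s_{ij})$ be a real symmetric $n\times n$ matrix whose entries on and above the diagonal are independent. Suppose that $s_{ij}$ has no atom larger than $\beta$ whenever $0<j-i\le d$. Then
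\[
\PP(S\text{ is singular})\le\frac{4n}{d}e^{-cd}.
\]
\end{theorem}

When $d/\log n\to\infty$, a zero row shows that the order $d$ of the exponent is optimal. We do not determine the best constant $c$. Theorems \ref{thm:main} and \ref{thm:dense} do not depend on \cite{LYY}.

\section{The proof for matrices with independent entries}

Section \ref{sec:cover} proves the covering theorem, and Section \ref{sec:main} applies it to kernel vectors. We write $x\cdot v=\sum_jx_jv_j$, without conjugation. The restriction of $v$ to a set $S$ of coordinates is $v_S$. A \emph{flat} is a complex affine subspace.

\subsection{An inverse Littlewood--Offord covering theorem}\label{sec:cover}

Let $b\ge2$ be an integer. A complex random variable is \emph{$(\beta,b)$-simple} if it has finite support and each of its atoms has mass in $[1/b,\beta]$. Such a variable takes at most $b$ values, and these values are unrestricted. The following lemma reduces our problem to simple variables.

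\begin{lemma}\label{lem:simple}
Suppose that $\beta+1/b<1$. Every law on $\CC$ with atoms at most $\beta$ is a mixture of $(\beta+1/b,b)$-simple laws.
\end{lemma}

\begin{proof}
Identify $\CC$ with $\RR$ by a Borel isomorphism, and let $Q$ be the quantile function of the law. Each level set of $Q$ is an interval of length at most $\beta$. Let $\omega$ and $t$ be independent and uniform on $(0,1)$ and $\{0,\dots,b-1\}$, respectively. Then $Q((\omega+t)/b)$ has the given law. For fixed $\omega$, each value arises from at most $\beta b+1$ choices of $t$.
\end{proof}

In this subsection $\xi=(\xi_1,\dots,\xi_m)$ has independent $(\beta,b)$-simple coordinates. For $S\subset[m]$, let $\mu_S$ be the law of $\xi_S$, and let $\Omega_S$ be its support. For $v\in\CC^m$ put
\[
\rho(v_S)=\max_{t\in\CC}\PP(\xi_S\cdot v_S=t),\qquad\rho(v)=\rho(v_{[m]}).
\]
Conditioning on the coordinates outside $S$ shows that $\rho(v)\le\rho(v_S)$. We use three classical facts.

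\begin{fact}\label{fact}
\leavevmode
\begin{enumerate}
\item[(a)] A flat of codimension $k$ in $\CC^S$ has $\mu_S$-measure at most $\beta^k$.
\item[(b)] If $v\ne0$, then $\rho(v)\le C_\beta|\supp v|^{-1/2}$.
\item[(c)] Let $\mathcal F$ be a real vector space of dimension at most $k$, consisting of real functions on a finite set $\Omega$. There are at most $(|\Omega|+1)^k$ sets of the form $\{f\ge0\}$ with $f\in\mathcal F$.
\end{enumerate}
\end{fact}

Part (a) is Odlyzko's observation \cite{Odl}: on the flat, some $k$ coordinates are determined by the others. Part (b) is the Kolmogorov--Rogozin inequality \cite{Rog}, applied to the variables $\re(e^{\mathrm i\theta}v_j\xi_j)$ for a generic $\theta$. Part (c) follows from the Sauer--Shelah lemma \cite{Sauer}, because these sets have VC dimension at most $k$ \cite{Dud}.

\begin{theorem}\label{thm:cover}
For all $\beta,\eta\in(0,1)$, $b\ge2$ and $M>0$ there is $q_0$ with the following property. Suppose that
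\[
q_0\le q\le\beta^{-(1-\eta)m}.
\]
Then there is a finite list of pairs $(U,\lambda)$, where $U$ is a linear subspace of $\CC^m$ and $\lambda\ge0$ is a weight, such that
\begin{align}
\sum_{(U,\lambda):\ v\in U}\lambda&\ge1\qquad\text{for every $v\in\CC^m$ with $\rho(v)\ge1/q$},\label{eq:covered}\\
\sum_{(U,\lambda)}\lambda\,q^{-\codim U}&\le e^{-Mm}.\label{eq:cost}
\end{align}
\end{theorem}

We call the left side of \eqref{eq:cost} the \emph{cost} of the list. One may think of the list as a randomized way of guessing linear relations satisfied by $v$. Sampling from the law of $\xi$ gives a correct relation with probability about $1/q$ per guess, which saves nothing. We need a positive proportion of $m$ guesses to succeed with much higher probability.

If deleting a few coordinates raises $\rho$ substantially, we sample without those coordinates. This is a variant of the comparison with a more concentrated random vector in \cite{KKS}. The remaining vectors correspond to the exceptional hyperplanes of \cite{TV}, which are treated there by Freiman-type theorems. We treat them using the ordering of the real line. Three lemmas are needed.

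\begin{lemma}\label{lem:sample}
Let $H\subset\CC^S$ be a flat with $\mu_S(H)\ge2\gamma$. Suppose that every flat $H'\subset H$ of dimension less than $h$ has $\mu_S(H')\le\gamma$. Then, with probability at least $\gamma^{h+1}$, independent samples $y_0,\dots,y_h$ from $\mu_S$ lie in $H$ and are affinely independent.
\end{lemma}

\begin{proof}
Given that the earlier samples lie in $H$, the next one lies in $H$ and outside their affine hull with probability at least $2\gamma-\gamma$.
\end{proof}

The second lemma says that conditioning on a flat of large codimension is visible on a small set of coordinates.

\begin{lemma}\label{lem:codim}
Let $T=T_1\cup\dots\cup T_\ell$ be a partition of a subset of $[m]$, and let $K\ge1$. Let $H\subset\CC^T$ be a flat with $\mu_T(H)>0$. Suppose that
\[
\PP(\xi_T\in H\mid\xi_I=x)\le K\mu_T(H)
\]
for every set $I=T_a\cup T_{a'}$ with $1\le a,a'\le\ell$ and every $x\in\Omega_I$. Then $\codim H\le4b\ell^4K^2$.
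\end{lemma}

\begin{proof}
After an affine change of each coordinate, we may assume that $\EE\xi_j=0$ and $\EE|\xi_j|^2=1$. Each atom has mass at least $1/b$, so $|\xi_j|^2\le b$ and $\EE|\xi_j|^4\le b$. Write $H=\{x:Px=z\}$, where $P$ is an orthogonal projection of rank $k=\codim H$ and $Pz=z$.

By the hypothesis and Bayes' formula, every function $f$ of the coordinates in $T_a\cup T_{a'}$ satisfies
\begin{equation}\label{eq:marginal}
\big|\EE[f\mid\xi_T\in H]\big|\le K\,\EE|f|\le K(\EE|f|^2)^{1/2}.
\end{equation}
On the event $\xi_T\in H$ we have the two identities
\[
\|z\|^2=\sum_{j\in T}\overline{z_j}\xi_j,\qquad
\|z\|^2-k=\sum_{i,j\in T}P_{ij}\big(\overline{\xi_i}\xi_j-\delta_{ij}\big).
\]
Split the first sum according to the part containing $j$. Each of the $\ell$ pieces has second moment at most $\|z\|^2$. So \eqref{eq:marginal} gives $\|z\|^2\le\ell K\|z\|$, and hence $\|z\|\le\ell K$.

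Split the second sum into $\ell^2$ pieces, according to the parts containing $i$ and $j$. Terms belonging to different sets $\{i,j\}$ are orthogonal in $L^2$. The second moment of each piece is therefore at most
\[
2\sum_{i\ne j}|P_{ij}|^2+b\sum_i|P_{ii}|^2\le bk.
\]
Now \eqref{eq:marginal} gives $k\le\ell^2K^2+\ell^2K\sqrt{bk}$. If $k>4b\ell^4K^2$, both terms on the right are less than $k/2$, which is a contradiction.
\end{proof}

The third lemma is the standard bound on the total influence of a monotone function; see \cite[Chapter 2]{OD}. Given $z,z'\in\CC^R$ and $j\in R$, let $z^j$ be the vector obtained from $z$ by replacing $z_j$ with $z'_j$.

\begin{lemma}\label{lem:influence}
Let $g(z)=\phi(\re(z\cdot u))$, where $u\in\CC^R$ and $\phi:\RR\to[0,1]$ is monotone. If $z,z'$ are independent samples from $\mu_R$, then
\[
\sum_{j\in R}\EE|g(z)-g(z^j)|\le\sqrt{|R|}.
\]
\end{lemma}

\begin{proof}
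Take independent uniform signs $\sigma_j$, and interchange $z_j$ and $z'_j$ whenever $\sigma_j=-1$. This preserves the law of $(z,z')$. Fix the original pair, and let $G(\sigma)$ be the value of $g$ at the first vector after the interchanges. Replacing the $j$th coordinate of that vector amounts to reversing $\sigma_j$.

The function $G$ is monotone in $\sigma_j$, in a direction that does not depend on the other signs. So the expected absolute change of $G$ when $\sigma_j$ is reversed equals $2|\EE\sigma_jG|$. By the Cauchy--Schwarz and Bessel inequalities, the sum of these numbers is at most $2\sqrt{|R|\operatorname{Var}G}\le\sqrt{|R|}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
We will choose an integer $K\ge2$, then $L\ge6$, and finally $q_0\ge KL$. Since $q_0\le\beta^{-m}$, we may assume that $m$ is large in terms of $\beta,b,\eta,K,L$. Put $r=\lfloor\eta m/3\rfloor$, so that
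\[
r\ge\eta m/4,\qquad\beta^{m-3r}\le1/q.
\]
Let $v$ satisfy $\rho(v)\ge1/q$. We say that $v$ is of \emph{type I} if $\rho(v_S)\ge K/q$ for some $S$ with $|S|\ge m-2r$, and of \emph{type II} otherwise. We construct one list for each type, each of cost at most $\frac12e^{-Mm}$.

\medskip\noindent\textbf{Step 1: Vectors of type I.}
For each $S$ with $|S|\ge m-2r$ and each affinely independent tuple $(y_0,\dots,y_r)$ in $\Omega_S$, include the pair
\[
U=\{u\in\CC^m:y_0\cdot u_S=\dots=y_r\cdot u_S\},\qquad
\lambda=\Big(\frac{2q}K\Big)^{r+1}\prod_{i=0}^r\mu_S(y_i).
\]
Each $U$ has codimension $r$. So the cost is at most
\[
2^mq\,(2/K)^{r+1}\le(2/\beta)^m(2/K)^{\eta m/4}.
\]
Fix $K$ so that this is at most $\frac12e^{-Mm}$.

If $v$ is of type I, then for some $S$ as above and some $t$, the flat $\{y:y\cdot v_S=t\}$ has measure at least $K/q$. By Fact \ref{fact}(a), flats of dimension less than $r$ in $\CC^S$ have measure at most $\beta^{m-3r}\le K/(2q)$. Lemma \ref{lem:sample} with $\gamma=K/(2q)$ now gives \eqref{eq:covered} for $v$.

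\medskip\noindent\textbf{Step 2: Confining most coordinates to a space of bounded dimension.}
Fix a set $R\subset[m]$ of size $r$, and put $T=[m]\setminus R$. Partition $T$ into $\ell=\lceil12/\eta\rceil$ sets of size at most $r/2$. Put
\[
k=16b\ell^4K^2,\qquad h=|T|-k.
\]
For an affinely independent tuple $\mathbf y=(y_0,\dots,y_h)$ in $\Omega_T$, the space
\[
V(\mathbf y)=\{u\in\CC^T:y_0\cdot u=\dots=y_h\cdot u\}
\]
has dimension $k$.

Let $v$ be of type II. Since $\rho(v_T)\ge1/q$, some level set $H$ of $y\mapsto y\cdot v_T$ has $\mu_T(H)\ge1/q$. Let $H'\subset H$ be a flat with $\mu_T(H')>1/(2q)$. If $I$ is a union of at most two parts of $T$, then $|T\setminus I|\ge m-2r$, and so
\[
\PP(\xi_T\in H'\mid\xi_I=x)\le\rho(v_{T\setminus I})<K/q\le2K\mu_T(H').
\]
Lemma \ref{lem:codim} gives $\codim H'\le k$, that is, $\dim H'\ge h$. Thus Lemma \ref{lem:sample} applies with $\gamma=1/(2q)$. For independent samples $y_0,\dots,y_h$ from $\mu_T$ it yields
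\begin{equation}\label{eq:learn}
\PP\big(\mathbf y\text{ is affinely independent and }v_T\in V(\mathbf y)\big)\ge(2q)^{-h-1}.
\end{equation}

A \emph{slab for $\mathbf y$} is a nonempty set of the form
\[
\{x\in\Omega_T:t_1\le\re(x\cdot u)\le t_2\},\qquad u\in V(\mathbf y),\quad t_1,t_2\in\RR.
\]
The functions $x\mapsto\re(x\cdot u)-t$, with $u\in V(\mathbf y)$ and $t\in\RR$, form a real vector space of dimension at most $2k+1$. By Fact \ref{fact}(c),
\begin{equation}\label{eq:slabs}
\#\{\text{slabs for }\mathbf y\}\le(b^m+1)^{4k+2}\le(2b)^{(4k+2)m}.
\end{equation}
This bound does not depend on $L$.

\medskip\noindent\textbf{Step 3: A thin slab that yields many relations.}
We continue with a vector $v$ of type II. Multiplying $v$ by a nonzero scalar changes neither its type nor the subspaces that contain it. We may therefore assume that the real part is injective on the finite set $\{x\cdot v_T:x\in\Omega_T\}$. Then every atom of $\re(\xi_T\cdot v_T)$ has mass at most $\rho(v_T)<K/q$. Let $\Phi$ be the distribution function of this real variable.

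Choose $t$ with $\PP(\xi\cdot v=t)\ge1/q$. For $z\in\Omega_R$ define
\[
f(z)=\PP(\xi_T\cdot v_T=t-z\cdot v_R),\qquad g(z)=\Phi\big(\re(t-z\cdot v_R)\big).
\]
We have $\EE f(\xi_R)\ge1/q$ and $f\le K/q$. Hence $\PP\big(f(\xi_R)\ge1/(2q)\big)\ge1/(2K)$.

Let $z,z'$ be independent samples from $\mu_R$. Call $j\in R$ \emph{good} if
\[
z_j\ne z'_j,\qquad f(z^j)\ge\frac1{2q},\qquad|g(z^j)-g(z)|\le\frac1L.
\]
The vector $z^j$ has law $\mu_R$, and $z_j$ is independent of it. So the first two conditions hold together with probability at least $(1-\beta)/(2K)$. By Lemma \ref{lem:influence} and Markov's inequality, the expected number of indices violating the third condition is at most $L\sqrt r$. Put
\[
\delta=\frac{(1-\beta)\eta}{16K},\qquad p=\lceil\delta m\rceil.
\]
The expected number of good indices is at least $2\delta m-L\sqrt m\ge p+1$. We can therefore fix $z,z'\in\Omega_R$ and a set $J$ of $p+1$ good indices.

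Now let
\[
\Sigma=\big\{x\in\Omega_T:|\Phi(\re(x\cdot v_T))-g(z)|\le1/L\big\}.
\]
For each $j\in J$, this set contains all $x\in\Omega_T$ with $x\cdot v_T=t-z^j\cdot v_R$. These points have total mass $f(z^j)\ge1/(2q)$. In particular $\Sigma$ is nonempty.

Let $t_1$ and $t_2$ be the least and greatest values of $\re(x\cdot v_T)$ on $\Sigma$. Since $\Phi$ is monotone, $\Sigma=\{x\in\Omega_T:t_1\le\re(x\cdot v_T)\le t_2\}$. So $\Sigma$ is a slab for every $\mathbf y$ with $v_T\in V(\mathbf y)$. Moreover,
\[
\mu_T(\Sigma)\le\Phi(t_2)-\Phi(t_1)+K/q\le3/L.
\]
We conclude that
\begin{equation}\label{eq:gain}
\PP\big(\xi_T\cdot v_T+z^j\cdot v_R=t\ \big|\ \xi_T\in\Sigma\big)\ge\frac L{6q}\qquad\text{for every }j\in J.
\end{equation}

\medskip\noindent\textbf{Step 4: The list for type II.}
The list does not depend on $v$. It has one member for each choice of
\begin{itemize}
\item an affinely independent tuple $\mathbf y=(y_0,\dots,y_h)$ in $\Omega_T$, and a slab $\Sigma$ for $\mathbf y$;
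\item points $z,z'\in\Omega_R$, and a set $J\subset\{j\in R:z_j\ne z'_j\}$ of size $p+1$;
\item points $x_j\in\Sigma$, one for each $j\in J$.
\end{itemize}
The corresponding pair is
\begin{gather*}
U=\{u\in\CC^m:u_T\in V(\mathbf y),\text{ and }x_j\cdot u_T+z^j\cdot u_R\text{ is the same for all }j\in J\},\\
\lambda=(2q)^{h+1}\Big(\frac{6q}L\Big)^{p+1}\prod_{i=0}^h\mu_T(y_i)\prod_{j\in J}\frac{\mu_T(x_j)}{\mu_T(\Sigma)}.
\end{gather*}
Given $v$ of type II, take $\Sigma,z,z',J$ from Step 3, and sum over $\mathbf y$ and $(x_j)_{j\in J}$. Then \eqref{eq:learn} and \eqref{eq:gain} give \eqref{eq:covered} for $v$.

For fixed $u_T$, the second condition in the definition of $U$ prescribes the differences between the $p+1$ numbers $(z'_j-z_j)u_j$, $j\in J$. These are $p$ independent equations in $u_R$. Hence $\codim U=h+p$. There are at most $(2b^2)^m$ choices of $(z,z',J)$. By \eqref{eq:slabs} and $q\le\beta^{-m}$, the cost is at most
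\[
(2b)^{(4k+2)m}(2b^2)^m\,2^{h+1}\Big(\frac6L\Big)^{p+1}q^2
\le\Big((2b)^{4k+4}\beta^{-2}(6/L)^\delta\Big)^m.
\]
Neither $k$ nor $\delta$ depends on $L$. So we can fix $L$ to make this at most $\frac12e^{-Mm}$. The two lists together prove the theorem.
\end{proof}

\subsection{Kernel vectors and the proof of Theorem \ref{thm:main}}\label{sec:main}

We start with two observations from linear algebra. The first lets us use a cover by subspaces in a union bound. It is a form of the row-by-row exposure in \cite{KKS}.

\begin{lemma}\label{lem:expose}
Let $X_1,\dots,X_w$ be independent, finitely supported random vectors in $\CC^n$. Let $\mathcal V$ be a fixed subset of a fixed subspace $V$ of dimension at most $D$. Suppose that $0<\gamma\le1$, and that $\PP(X_i\cdot v=0)\le\gamma$ for all $i$ and all $v\in\mathcal V$. Then
\[
\PP(\exists v\in\mathcal V:X_1\cdot v=\dots=X_w\cdot v=0)\le\min\big(2^w,(w+1)^D\big)\,\gamma^{w-D}.
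\]
\end{lemma}

\begin{proof}
Let $V_i=\{v\in V:X_1\cdot v=\dots=X_i\cdot v=0\}$. Call step $i$ \emph{idle} if $V_{i-1}$ meets $\mathcal V$ and $V_i=V_{i-1}$. Given the earlier steps, step $i$ is idle with probability at most $\gamma$. On the event in question, every step that is not idle lowers the dimension, so there are at most $D$ such steps. Take a union bound over the set of these steps.
\end{proof}

The second is block Gaussian elimination. Schur complements are a standard tool for structured random matrices; see for example \cite{Cook}.

\begin{lemma}\label{lem:schur}
Let $B$ be a square matrix whose index set is partitioned into $I_1,\dots,I_p$. There are matrices $F_t$ such that the numbers $\kappa_t=\corank(B_{I_t,I_t}+F_t)$ satisfy
\[
\corank B\le\kappa_1+\dots+\kappa_p.
\]
For each $t$, the matrix $F_t$ and the numbers $\kappa_1,\dots,\kappa_{t-1}$ are functions of the entries outside $I_t\times I_t$. If $B$ is real symmetric and $\kappa_1=\dots=\kappa_{t-1}=0$, then $F_t$ is real symmetric.
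\end{lemma}

\begin{proof}
Before step $t$ we have sets $R,R'\subset I_1\cup\dots\cup I_{t-1}$ for which $B_{R,R'}$ is invertible. Initially both are empty. Put
\[
F_t=-B_{I_t,R'}(B_{R,R'})^{-1}B_{R,I_t},
\]
with $F_t=0$ if the sets are empty. Choose, by a fixed rule, an invertible submatrix of $B_{I_t,I_t}+F_t$ of size $|I_t|-\kappa_t$. Add its row indices to $R$ and its column indices to $R'$. By Schur's determinant formula, $B_{R,R'}$ remains invertible. At the end it has size $\sum_t(|I_t|-\kappa_t)$, which proves the inequality.

The assertion about dependence is clear from the construction. If $\kappa_1=\dots=\kappa_{t-1}=0$, then $R=R'$ before step $t$, which gives the last assertion.
\end{proof}

We will treat all three patterns at once, by dividing the indices into cells.

\begin{definition}
Let $d,\Delta\ge1$ be integers. A pattern, together with a partition of $[n]$ into \emph{cells}, is \emph{$(d,\Delta)$-admissible} if the following conditions hold.
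\begin{enumerate}
\item Each cell $I$ satisfies $d/\Delta\le|I|\le\Delta d$, and $i\sim j$ for all $i,j\in I$.
\item For each cell $I$, at most $\Delta$ cells meet $\bigcup_{i\in I}N(i)$. We write $W(I)$ for the union of these cells.
\item Any two cells are joined by a chain of linked cells. Here $I$ and $I'$ are \emph{linked} if there are $J\subset I$ and $J'\subset I'$, each of size at least $d/\Delta$, with $j\sim j'$ for all $j\in J$ and $j'\in J'$.
\end{enumerate}
\end{definition}

For $i\in I$ we have $I\subset N(i)\subset W(I)$ and $|W(I)|\le\Delta^2d$. In particular, the sum $Z$ in \eqref{eq:Z} satisfies
\begin{equation}\label{eq:Zlower}
Z\ge n\beta^{\Delta^2d}.
\end{equation}

\begin{theorem}\label{thm:general}
For all $\beta\in(0,1)$, $\Delta\ge1$ and $\eps>0$ there is $C$ with the following property. Let $A$ be $\beta$-random on a $(d,\Delta)$-admissible pattern whose cells satisfy
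\begin{equation}\label{eq:short}
\sum_I\beta^{|I|}\le e^{-\eps d}.
\end{equation}
Then $\PP(A\text{ is singular})\le Ce^{\eps d}Z$.
\end{theorem}

Theorems \ref{thm:dense} and \ref{thm:general} both rest on a structure theorem for kernel vectors. To state it, consider an admissible pattern and a matrix $A$ with independent entries. Assume that the entries on the pattern are $(\beta,b)$-simple and that the others are deterministic. Write $X_i$ for the $i$th row of $A$, and put
\[
\rho_i(v)=\max_{t\in\CC}\PP(X_i\cdot v=t).
\]
This is the quantity $\rho(v_{N(i)})$ of Section \ref{sec:cover}, for the random vector $\xi=(a_{ij})_{j\in N(i)}$.

Let $\mathcal G_k$ be the event that $\corank A_{W^c,W^c}\le k$ whenever $W$ is a cell or one of the sets $W(I)$. The empty matrix has corank zero.

A \emph{move} leads from an index in a cell $I$ to any index in $W(I)$. Moves are reversible, because $\sim$ is symmetric. Given $\eta>0$, let $m_i$ be the minimum of $|N(j)|$ over all $j$ that can be reached from $i$ in at most $\eta d$ moves.

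\begin{theorem}\label{thm:structure}
Fix $\beta,\eta\in(0,1)$, $b\ge2$, $\Delta\ge1$, $k\ge0$ and $M>0$. There are $s$ and $d_0$, depending only on these parameters, such that the following holds in the setting above when $d\ge d_0$. Consider two properties of a vector $v\in\CC^n$:
\begin{enumerate}
\item[(i)] $v$ has fewer than $s$ nonzero coordinates in every cell;
\item[(ii)] $\rho_i(v)\le\beta^{(1-\eta)m_i}$ for every $i\in[n]$.
\end{enumerate}
The probability that $\mathcal G_k$ holds and some $v\in\ker A$ has neither property is at most $ne^{-Md}$.
\end{theorem}

We first deduce the main results from Theorem \ref{thm:structure}.

\begin{proof}[Proof of Theorem \ref{thm:dense} assuming Theorem \ref{thm:structure}]
Choose $b$ with $\beta+1/b<\min(1,e^{\eps/2}\beta)$. Apply Lemma \ref{lem:simple} to each entry and condition on the components of the mixtures. This shows that it suffices to prove the theorem for $(\beta,b)$-simple entries, with $n$ large in terms of $b$ as well.

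The full pattern with one cell is $(n,1)$-admissible. For it, $m_i=n$ and $\mathcal G_0$ always holds. Apply Theorem \ref{thm:structure} with the event $\mathcal G_0$, with $M=k\log(1/\beta)$, and with $\eta$ chosen so that $\beta^{-\eta}\le e^{\eps/2}$. Outside an event of probability $n\beta^{kn}$, every kernel vector satisfies (i) or (ii). There are then two ways in which the corank can be at least $k$.

Suppose first that some kernel vector satisfies (ii). Some $k$ rows lie in the span of the other rows, and the other rows have the same kernel as $A$. Fix the indices of the $k$ rows, expose the other rows, and select a vector satisfying (ii) in their kernel. The $k$ rows all annihilate it with probability at most $\beta^{(1-\eta)kn}$. So this case has probability at most $n^k\beta^{(1-\eta)kn}$.

Suppose next that every kernel vector satisfies (i). The support of a generic kernel vector contains the supports of all the others. So the kernel is supported on a set $S$ with $|S|<s$. Then some $k$ columns indexed by $S$ lie in the span of the other columns indexed by $S$. By Fact \ref{fact}(a), this case has probability at most $(2n)^s\beta^{k(n-s)}$.

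For large $n$, the sum of the three bounds is at most $(e^\eps\beta)^{kn}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general} assuming Theorem \ref{thm:structure}]
Choose $b$ so that $\beta'=\beta+1/b$ satisfies $\beta'<1$ and $(\beta'/\beta)^{\Delta^2}\le e^{\eps/2}$. Replacing $\beta$ by $\beta'$ multiplies both $Z$ and the left side of \eqref{eq:short} by at most $e^{\eps d/2}$. So it is enough to prove the theorem with parameters $\beta'$ and $\eps/2$, after conditioning as in Lemma \ref{lem:simple} and on the entries off the pattern. Renaming the parameters, we may assume that we are in the setting of Theorem \ref{thm:structure}. By \eqref{eq:Zlower}, we may also assume that $d$ is large.

\medskip\noindent\textbf{Step 1: The exceptional events.}
Fix an integer $k$ with $e^{-k\eps/2}\le\beta^{\Delta^2}$. For a cell $I$, put $x_I=(e^{\eps/(2\Delta)}\beta)^{|I|}$. By \eqref{eq:short}, $\sum_Ix_I\le e^{-\eps d/2}$.

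Let $W$ be a union of cells. Apply Lemma \ref{lem:schur} to $A_{W^c,W^c}$, partitioned into its cells $I_1,\dots,I_p$. Deterministic shifts do not change the masses of atoms. So Theorem \ref{thm:dense}, applied conditionally on the entries outside $I_t\times I_t$, gives
\[
\PP(\kappa_t\ge j\mid\kappa_1,\dots,\kappa_{t-1})\le x_{I_t}^{\,j}\qquad(0\le j\le k).
\]
If $\sum_t\kappa_t\ge k$, there are integers $0\le j_t\le\kappa_t$ with sum $k$. Therefore
\[
\PP(\corank A_{W^c,W^c}\ge k)\le\sum_{j_1+\dots+j_p=k}\ \prod_tx_{I_t}^{\,j_t}\le\Big(\sum_Ix_I\Big)^k\le\beta^{\Delta^2d}.
\]
The event $\mathcal G_k$ involves at most $2n$ sets $W$. By \eqref{eq:Zlower}, $\PP(\mathcal G_k^c)\le2Z$.

Apply Theorem \ref{thm:structure} with this $k$, with $M=\Delta^2\log(1/\beta)$, and with $\eta$ so small that $(\Delta\beta^{-\Delta^2})^\eta\le e^{\eps/2}$. Outside an event of probability $3Z$, the event $\mathcal G_k$ holds and every kernel vector satisfies (i) or (ii).

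\medskip\noindent\textbf{Step 2: Kernel vectors with property (i).}
Suppose that $\mathcal G_k$ holds and that $v\in\ker A$ satisfies (i), with $v_j\ne0$. Let $I$ be the cell of $j$, let $W=W(I)$, and let $S=W\cap\supp v$. Then $|S|\le\Delta s$. For a given $j$ there are at most $(\Delta^2d+1)^{\Delta s}$ choices of $S$.

Fix $j$ and $S$, and condition on rows outside $W$ for which $\corank A_{W^c,W^c}\le k$. The vectors annihilated by these rows and vanishing on $W$ form a space of dimension at most $k$. So those annihilated by these rows and vanishing on $W\setminus S$ form a space of dimension at most $\Delta s+k$.

If $u$ is a fixed vector with $u_j\ne0$, then $\PP(X_i\cdot u=0)\le\beta$ for each $i\in N(j)$. These rows have not been exposed, since $N(j)\subset W$. By Lemma \ref{lem:expose}, the conditional probability that $v$ exists is at most
\[
(\Delta^2d+1)^{\Delta s+k}\beta^{|N(j)|-\Delta s-k}.
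\]
Summing over $S$ and $j$ gives $d^{O(1)}Z$.

\medskip\noindent\textbf{Step 3: Kernel vectors with property (ii).}
Suppose that $A$ is singular and has a kernel vector satisfying (ii). Some row $X_i$ lies in the span of the other rows, which then have the same kernel as $A$. Fix $i$, expose the other rows, and select a vector satisfying (ii) in their kernel. The row $X_i$ annihilates it with probability at most $\beta^{(1-\eta)m_i}$.

At most $\Delta d\cdot\Delta^{\eta d}$ indices lie within $\eta d$ moves of a given index. So this case has probability at most
\[
\sum_i\beta^{(1-\eta)m_i}\le\Delta d\cdot\Delta^{\eta d}\sum_j\beta^{(1-\eta)|N(j)|}\le\Delta d\,e^{\eps d/2}Z.
\]
Adding the bounds from the three steps proves the theorem.
\end{proof}

Condition \eqref{eq:short} limits $n$ in terms of $d$. A second elimination, with exponentially long pieces, removes this limit for our three patterns.

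\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:structure}]
By enlarging $C$, we may assume that $d$ is large. Put $\nu=1$ for the band and the periodic band, and $\nu=2$ for the block band. For each $\nu$ there is a \emph{cyclic} pattern and an \emph{open} pattern. For $\nu=1$ the open pattern is the band. For $\nu=2$ it has at least two blocks, and blocks are adjacent only if they are consecutive. Counting neighbors gives
\begin{equation}\label{eq:Zbands}
Z\le2d\beta^{\nu d}+n\beta^{(\nu+1)d}\quad\text{(open)},\qquad Z\le n\beta^{(\nu+1)d}\quad\text{(cyclic)}.
\end{equation}

We take consecutive intervals as cells. For $\nu=1$, all cells have length $d$, except for at most two whose lengths lie in $[d/2,d]$. These two arise by merging a nonzero remainder with the preceding interval and halving the result. For $\nu=2$, each cell is a union of two blocks, except for at most one cell which is a single block.

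These partitions are $(d,5)$-admissible. Indeed, the neighbors of a cell lie in that cell and in at most two cells on either side. Consecutive cells are linked by the $\lceil d/5\rceil$ indices on each side of their common boundary. Also,
\[
\sum_I\beta^{|I|}\le2\beta^{d/2}+n\beta^{\nu d}.
\]

Choose $\eta\in(0,1/2)$ with $\beta^{-\eta}\le e^{\eps/2}$, and put $n_0=d\lceil\beta^{-(\nu-\eta)d}\rceil$. If $n\le2n_0$, the last display is at most $6d\beta^{\eta d}$. Then \eqref{eq:short} holds with some fixed $\eps'\in(0,\eps/2]$ in place of $\eps$. Theorem \ref{thm:general} gives, for both the open and the cyclic patterns,
\begin{equation}\label{eq:shortbound}
\PP(A\text{ is singular})\le C'e^{\eps d/2}Z\qquad(n\le2n_0).
\end{equation}
Together with \eqref{eq:Zbands}, this proves the theorem for $n\le2n_0$.

Now let $n>2n_0$. Divide $[n]$ into at most $n/n_0$ intervals with lengths in $[n_0,2n_0]$, taking unions of blocks when $\nu=2$. Apply Lemma \ref{lem:schur} to this partition. Conditionally on the entries outside $I_t\times I_t$, the matrix $A_{I_t,I_t}+F_t$ is $\beta$-random on the open pattern. By \eqref{eq:Zbands} and \eqref{eq:shortbound},
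\begin{align*}
\PP(A\text{ is singular})&\le\frac n{n_0}\,C'e^{\eps d/2}\big(2d\beta^{\nu d}+2n_0\beta^{(\nu+1)d}\big)\\
&\le2C'e^{\eps d/2}\,n\big(\beta^{(2\nu-\eta)d}+\beta^{(\nu+1)d}\big).
\end{align*}
Since $2\nu\ge\nu+1$, this is at most $4C'e^{\eps d}n\beta^{(\nu+1)d}$.
\end{proof}

It remains to prove the structure theorem.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We show that two local scenarios, (A) and (B), are unlikely. We then check that if neither occurs, every kernel vector satisfies (i) or (ii).

\medskip\noindent\textbf{Choice of constants.}
Choose $\Lambda\ge2$ with $\Lambda^\eta\ge\beta^{-\Delta^2}$. Then choose $M'$ so that
\begin{equation}\label{eq:Mprime}
(4\Lambda\beta^{-k})^{\Delta^2}e^{-M'/\Delta}\le e^{-M-1}.
\end{equation}
Let $q_0\ge2\Lambda$ be given by Theorem \ref{thm:cover} for $\beta,\eta,b,M'$. Choose $\theta\in(0,1/q_0]$ so that
\begin{equation}\label{eq:theta}
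8^\Delta\theta^{1/(2\Delta)}\le e^{-M-1}.
\end{equation}
By Fact \ref{fact}(b), there is an integer $s$ such that
\begin{equation}\label{eq:s}
|N(i)\cap\supp v|\ge s\quad\Longrightarrow\quad\rho_i(v)\le\theta.
\end{equation}

\medskip\noindent\textbf{Scenario (A): A local maximum of intermediate size.}
This is the event that $\mathcal G_k$ holds and that, for some $v\in\ker A$, some cell $I$ and some $i\in I$,
\begin{equation}\label{eq:A}
\beta^{(1-\eta)|N(i)|}\le\rho_i(v)\le1/q_0,\qquad\rho_j(v)\le\Lambda\rho_i(v)\quad\text{for all }j\in W(I).
\end{equation}
Fix $i$, and write $W=W(I)$ and $m=|N(i)|$. There are $O(d)$ numbers $q\ge q_0$ of the form $2^{-t}\beta^{-(1-\eta)m}$ with $t\ge0$ an integer. For one of them, $1/q\le\rho_i(v)\le2/q$. Fix this $q$ too, and take the list of Theorem \ref{thm:cover} for the law of $(a_{ij})_{j\in N(i)}$. The list is deterministic.

Condition on rows outside $W$ for which $\corank A_{W^c,W^c}\le k$. Let $V\subset\CC^n$ be the kernel of these rows. The map $v\mapsto v_W$ on $V$ has a kernel of dimension at most $k$. Hence, for every subspace $U\subset\CC^{N(i)}$,
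\[
\dim\{v\in V:v_{N(i)}\in U\}\le k+|W|-\codim U.
\]
Let $\mathcal E_U$ be the event that $\ker A$ contains a vector $v$ with $v_{N(i)}\in U$ and with $\rho_j(v)\le2\Lambda/q$ for all $j\in W$. Lemma \ref{lem:expose}, applied to the rows in $W$, bounds the conditional probability of $\mathcal E_U$ by
\[
2^{|W|}(2\Lambda/q)^{\codim U-k}\le(4\Lambda)^{|W|}q^k\,q^{-\codim U}.
\]

If scenario (A) occurs with these $i$ and $q$, then $\sum_{(U,\lambda)}\lambda\mathbf 1_{\mathcal E_U}\ge1$ by \eqref{eq:covered}. Take expectations and use \eqref{eq:cost}. Since $d/\Delta\le m\le|W|\le\Delta^2d$, the probability is at most
\[
(4\Lambda)^{|W|}\beta^{-km}e^{-M'm}\le e^{-(M+1)d},
\]
by \eqref{eq:Mprime}. Summing over $i$ and $q$ shows that scenario (A) has probability at most $\frac12ne^{-Md}$ for large $d$.

\medskip\noindent\textbf{Scenario (B): Too few nonzero coordinates in a cell.}
This is the event that $\mathcal G_k$ holds and that, for some $v\in\ker A$ and some cell $I$,
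\begin{equation}\label{eq:B}
\#\{i\in I:\rho_i(v)\le\theta\}\ge|I\cap\supp v|+\frac d{2\Delta}.
\end{equation}
Fix $I$, the set $J=\{i\in I:\rho_i(v)\le\theta\}$ and the set $S=I\cap\supp v$. There are at most $4^{|I|}$ choices for the two sets. Condition on rows outside $I$ for which $\corank A_{I^c,I^c}\le k$. The vectors annihilated by these rows and vanishing on $I\setminus S$ form a space of dimension at most $|S|+k$.

By Lemma \ref{lem:expose}, applied to the rows in $J$, the conditional probability that $v$ exists is at most $2^{|I|}\theta^{|J|-|S|-k}$. By \eqref{eq:theta}, scenario (B) has probability at most
\[
n\,8^{\Delta d}\,\theta^{d/(2\Delta)-k}\le\tfrac12ne^{-Md}
\]
for large $d$.

\medskip\noindent\textbf{Conclusion.}
Suppose that $\mathcal G_k$ holds, that neither scenario occurs, and that $d\ge2\Delta s$. Let $v\in\ker A$ fail (i). Call a cell \emph{heavy} if it contains at least $s$ nonzero coordinates of $v$. At least one cell is heavy, and we claim that all cells are.

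Let $I$ be heavy. By \eqref{eq:s}, $\rho_i(v)\le\theta$ for every $i\in I$. Since \eqref{eq:B} fails for $I$, the vector $v$ has fewer than $d/(2\Delta)$ zero coordinates in $I$. Let $I'$ be linked to $I$ through $J\subset I$ and $J'\subset I'$. Then $J$ contains more than $d/(2\Delta)\ge s$ nonzero coordinates of $v$. By \eqref{eq:s}, $\rho_i(v)\le\theta$ for every $i\in J'$. Since \eqref{eq:B} fails for $I'$,
\[
|I'\cap\supp v|>|J'|-\frac d{2\Delta}\ge s.
\]
So $I'$ is heavy. The claim follows, because any two cells are joined by a chain of linked cells. In particular,
\begin{equation}\label{eq:allsmall}
\rho_j(v)\le\theta\le1/q_0\qquad\text{for every }j\in[n].
\end{equation}

Suppose now that (ii) fails at an index $i$. Then
\[
\rho_i(v)>\beta^{(1-\eta)m_i}\ge\beta^{\Delta^2d}\ge\Lambda^{-\eta d}.
\]
Starting from $i$, make moves that multiply the current value of $\rho_j(v)$ by more than $\Lambda$, for as long as possible. These values never exceed one, so the process stops after at most $\eta d$ moves, at an index $i'$. By the definition of $m_i$ we have $|N(i')|\ge m_i$. Therefore
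\[
\rho_{i'}(v)\ge\rho_i(v)>\beta^{(1-\eta)|N(i')|}.
\]
Together with \eqref{eq:allsmall} and the stopping rule, this shows that \eqref{eq:A} holds at $i'$. But scenario (A) does not occur. Hence $v$ satisfies (ii).
\end{proof}

\section{The proof for symmetric band matrices}

We use the following case of \cite[Theorem 1.1]{LYY}.

\begin{theorem}[Liang, Yu and Yu]\label{thm:LYY}
For every $\beta\in(0,1)$ there is $c_\beta>0$ such that the following holds for every $m\ge1$. Let $B$ be a real symmetric $m\times m$ matrix whose entries on and above the diagonal are independent. Suppose that no entry above the diagonal has an atom larger than $\beta$. Then $\PP(\det B=0)\le2e^{-c_\beta m}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:sym}]
As in the proof of Theorem \ref{thm:main}, divide $[n]$ into intervals $I_1,\dots,I_p$ with lengths in $[d/2,d]$. Then $p\le2n/d$. Apply Lemma \ref{lem:schur}. If $S$ is singular, there is a first index $t$ with $\kappa_t>0$.

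Fix $t$, and condition on entries outside $I_t\times I_t$ for which $\kappa_1=\dots=\kappa_{t-1}=0$. Then $F_t$ is a fixed real symmetric matrix, so $S_{I_t,I_t}+F_t$ satisfies the hypotheses of Theorem \ref{thm:LYY}. It is singular with probability at most $2e^{-c_\beta d/2}$. Summing over $t$ proves the theorem with $c=c_\beta/2$.
\end{proof}

\end{document}
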